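\documentclass[a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb}
\renewcommand{\mod}{\operatorname{mod}\nolimits}
\newcommand{\add}{\operatorname{add}\nolimits}
\newcommand{\Hom}{\operatorname{Hom}\nolimits}
\newcommand{\End}{\operatorname{End}\nolimits}
\newcommand{\Ext}{\operatorname{Ext}\nolimits}
\newcommand{\Aut}{\operatorname{Aut}\nolimits}
\newcommand{\GL}{\operatorname{GL}\nolimits}
\newcommand{\gl}{\operatorname{gl.dim}\nolimits}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ul}{\underline}
\newcommand{\Z}{{\mathbf Z}}
\newcommand{\SSS}{{\mathbf S}}
\newcommand{\CC}{{\mathcal C}}
\newcommand{\DD}{{\mathcal D}}
\newcommand{\UU}{{\mathcal U}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}

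\begin{document}

\title{Cluster tilting and periodicity for self-injective algebras}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Lambda$ be a finite dimensional self-injective algebra over a perfect field, without semisimple blocks.
We prove that either the Betti numbers of $\Lambda/J$ tend to infinity, or all simple modules are periodic and $\Lambda$ is twisted periodic.
No finite generation of cohomology is assumed.
It follows that every such algebra with an $n$-cluster tilting module is twisted periodic, which strengthens the complexity bound of Erdmann and Holm.
For non-negatively graded algebras whose degree zero part has finite global dimension we obtain a converse: the Betti numbers are bounded if and only if a finite cyclic covering has an $n$-cluster tilting module for some $n$.
We also deduce the finite generation conjecture of Etingof and Ostrik for finite tensor categories of complexity one.
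\end{abstract}
\maketitle

\tableofcontents

Higher Auslander-Reiten theory \cite{I1,I2,I3} replaces the module category of a representation-finite algebra by an $n$-cluster tilting subcategory with an additive generator.
One would like to know which consequences of representation-finiteness survive this replacement.
For algebras of global dimension at most $n$, Iyama showed that the answer is governed by the orbits of the $n$-Auslander-Reiten translation $\tau_n$ \cite{I3}.
This paper deals with the opposite extreme, the self-injective algebras, where the basic classical consequence is periodicity.

Over a representation-finite self-injective algebra the syzygy functor $\Omega$ permutes a finite set of modules, so every non-projective simple module is periodic.
Green, Snashall and Solberg \cite{GSS} deduced that the algebra is twisted periodic as a bimodule, and Dugas \cite{D} removed the twist.
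An algebra with an $n$-cluster tilting module is usually representation-infinite, and its simple modules need not lie in the cluster tilting subcategory, so this argument is not available.
Erdmann and Holm \cite{EH} proved the weaker statement that all modules have bounded Betti numbers.
Twisted periodicity is known for large families of examples. In particular Chan, Darp\"o, Iyama and Marczinzik \cite{CDIM} proved that it is equivalent to bounded Betti numbers for trivial extension algebras.
To our knowledge the general case has been open.

The difficulty is that bounded does not imply periodic.
For group algebras and complete intersections the implication is a theorem of Alperin \cite{A} and Eisenbud \cite{Ei}, and it rests on the finite generation of cohomology.
Over a finite field it follows by counting.
In general it is false, even for modules over local self-injective algebras \cite{S,GP}: the syzygies can run through infinitely many points of an algebraic family.

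Our main result says that this never happens for the module $\Lambda/J$.
It is even enough that infinitely many of its Betti numbers lie below a fixed bound.
The proof regards the syzygies of the \emph{bimodule} $\Lambda$ as points of one algebraic variety.
The functors given by nearby points differ by a small deformation, and the direct sum of a simple module and a projective module has no non-trivial small deformations.
This last observation is the idea behind Rouquier's proof that the identity component of the outer automorphism group is invariant under stable equivalences of Morita type \cite{R}; see also \cite{L}.
What we add is its use, together with the noetherian property of the variety, to force a repetition in the sequence of syzygies.

Two limits of the results should be stated.
First, they concern self-injective algebras only. This cannot be avoided, since a $2$-cluster tilting module does not bound the growth of resolutions over a general algebra \cite{MV}.
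Second, we prove twisted periodicity and not periodicity.
Under a hypothesis on Betti numbers alone this is the best possible conclusion, by Enomoto's counterexample \cite{En} to the periodicity conjecture of Erdmann and Skowro\'nski \cite{ES}.
We do not decide whether a cluster tilting module allows one to remove the twist.

\medskip
\noindent{\bf Conventions }
Algebras are non-zero and finite dimensional over a field $k$, and modules are finite dimensional right modules unless we say otherwise.
For an algebra $\Lambda$ we write $J$ for the Jacobson radical, $\Lambda^e=\Lambda^{\op}\otimes_k\Lambda$ for the enveloping algebra and $\ul{\mod}\Lambda$ for the stable category.
We put $D=\Hom_k(-,k)$ and $\nu=-\otimes_\Lambda D\Lambda$.
The syzygy $\Omega X$ is the kernel of a projective cover of $X$, and the cosyzygy $\Omega^{-1}X$ is defined dually.

\section{Our results}

Throughout this section, $\Lambda$ satisfies the following condition.
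\begin{itemize}
\item[(S)] $\Lambda$ is self-injective, no simple $\Lambda$-module is projective, and $\Lambda/J$ is separable over $k$.
\end{itemize}
The second requirement only discards semisimple blocks. The third is automatic if $k$ is perfect.

\subsection{Betti numbers and periodicity}

\begin{definition}
The \emph{Betti numbers} of $X\in\mod\Lambda$ are
\[\beta_i(X):=\dim_k\Ext^i_\Lambda(X,\Lambda/J)\qquad(i\ge0).\]
For an automorphism $\sigma$ of $\Lambda$, let ${}_\sigma\Lambda$ be the bimodule $\Lambda$ with the left action twisted by $\sigma$.
We call $\Lambda$ \emph{twisted periodic} if $\Omega^N_{\Lambda^e}(\Lambda)\simeq{}_\sigma\Lambda$ for some $N>0$ and some $\sigma$, and \emph{periodic} if one can take $\sigma=1$.
\end{definition}

The main theorem of this paper is the following.

\begin{theorem}\label{main}
The following conditions are equivalent.
\begin{itemize}
\item[(a)] The sequence $\beta_i(\Lambda/J)$ does not tend to infinity.
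\item[(b)] The sequence $\beta_i(\Lambda/J)$ is bounded.
\item[(c)] There exists $N>0$ such that $\Omega^NS\simeq S$ for every simple $\Lambda$-module $S$.
\item[(d)] $\Lambda$ is twisted periodic.
\end{itemize}
\end{theorem}

The new implication is (a)$\Rightarrow$(c).
The equivalence of (c) and (d) is due to Green, Snashall and Solberg \cite{GSS} for algebraically closed fields, and we include a proof for completeness.
The following well-known example shows that $\Lambda/J$ cannot be replaced by an arbitrary module.

\begin{example}\normalfont
Let $\Lambda=k\langle x,y\rangle/(x^2,\,y^2,\,xy+qyx)$, where $q\in k^\times$ is not a root of unity.
Put $X_\lambda:=\Lambda/(x+\lambda y)\Lambda$ for $\lambda\in k^\times$.
Since $(x+\lambda y)(x+\mu y)=(\lambda-q\mu)yx$, we have $\Omega X_\lambda\simeq X_{\lambda/q}$.
So $X_\lambda$ has constant Betti numbers and is not periodic.
Here $\beta_i(\Lambda/J)=i+1$, in accordance with Theorem \ref{main}.
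\end{example}

Etingof and Ostrik conjectured that the cohomology of every finite tensor category is finitely generated \cite{EO}.
Theorem \ref{main} gives the first case beyond semisimple categories, ordered by the growth of resolutions.
It applies for instance to the modules over a finite dimensional Hopf algebra.

\begin{corollary}\label{tensor}
Let $\CC$ be a non-semisimple finite tensor category over an algebraically closed field $k$, and $P_\bullet$ a minimal projective resolution of the unit object $\mathbf 1$.
Assume that the length of $P_i$ does not tend to infinity.
Then $\mathbf 1$ is periodic, and there is a homogeneous element $u\in\Ext^*_\CC(\mathbf 1,\mathbf 1)$ of positive degree such that $\Ext^*_\CC(\mathbf 1,X)$ is a finitely generated $k[u]$-module for every $X\in\CC$.
\end{corollary}

\subsection{$n$-cluster tilting for self-injective algebras}

Let $n\ge1$. A functorially finite subcategory $\CC$ of $\mod\Lambda$ is \emph{$n$-cluster tilting} if, for every $X\in\mod\Lambda$,
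\[X\in\CC\iff\Ext^i_\Lambda(\CC,X)=0\ (0<i<n)\iff\Ext^i_\Lambda(X,\CC)=0\ (0<i<n).\]
A module $M$ is \emph{$n$-cluster tilting} if $\add M$ is.
The same definition is used in triangulated categories.
For $n=1$ such a module exists precisely when $\Lambda$ is representation-finite.

\begin{theorem}\label{CT}
If $\Lambda$ has an $n$-cluster tilting module for some $n\ge1$, then $\Lambda$ is twisted periodic.
In particular, all simple $\Lambda$-modules are periodic.
\end{theorem}

The twist is invisible on modules without self-extensions, and this has the following consequences.

\begin{corollary}\label{rigid}
Assume that $\Lambda$ has an $n$-cluster tilting module, or more generally that $\beta_i(\Lambda/J)$ does not tend to infinity.
Then there exists $N>0$ with the following properties.
\begin{itemize}
\item[(a)] If $\Ext^1_\Lambda(X,X)=0$, then $\Omega^NX\simeq X$ in $\ul{\mod}\Lambda$.
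\item[(b)] If $\Ext^i_\Lambda(X,X)=0$ for $0<i\le N$, then $X$ is projective.
\item[(c)] If $\mod\Lambda$ has an $m$-cluster tilting subcategory, then $m\le N$.
\end{itemize}
\end{corollary}

By (b), these algebras satisfy Tachikawa's second conjecture, which is false for self-injective algebras in general \cite{O}.

An $n$-cluster tilting object $M$ of a triangulated category is called \emph{$n\Z$-cluster tilting} if $\add M=\add M[n]$.
The derived Auslander-Iyama correspondence of Jasso and Muro \cite{JM} describes the endomorphism algebras of such objects by a condition on bimodules.
We can replace it by a numerical condition.

\begin{corollary}\label{correspondence}
Assume that $k$ is perfect and $\Lambda$ is basic. The following conditions are equivalent.
\begin{itemize}
\item[(a)] For some $n\ge1$, $\Lambda$ is the endomorphism algebra of an $n\Z$-cluster tilting object in a Hom-finite Krull-Schmidt algebraic triangulated category.
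\item[(b)] The sequence $\beta_i(\Lambda/J)$ does not tend to infinity.
\end{itemize}
\end{corollary}

\subsection{$n$-cluster tilting for coverings}

For graded algebras, Theorem \ref{CT} has a converse up to finite coverings.
Let $\Lambda=\bigoplus_{i\ge0}\Lambda_i$ be graded and $m\ge1$.
Regard $\Lambda$ as a $\Z/m\Z$-graded algebra with components $\Lambda_{\bar\imath}$, and put
\[\Lambda^{[m]}:=(\Lambda_{\bar\imath-\bar\jmath})_{\bar\imath,\bar\jmath\in\Z/m\Z}.\]
This matrix algebra is self-injective, and $\mod\Lambda^{[m]}$ is equivalent to the category of $\Z/m\Z$-graded $\Lambda$-modules.

\begin{theorem}\label{covering}
Assume that $k$ is algebraically closed and that $\Lambda=\bigoplus_{i\ge0}\Lambda_i$ is ring-indecomposable with $\gl\Lambda_0<\infty$.
The following conditions are equivalent.
\begin{itemize}
\item[(a)] The sequence $\beta_i(\Lambda/J)$ does not tend to infinity.
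\item[(b)] For some $m,n\ge1$, the algebra $\Lambda^{[m]}$ has an $n$-cluster tilting module.
\item[(c)] For infinitely many $n$, there exists $m\ge1$ such that $\Lambda^{[m]}$ has an $n$-cluster tilting module.
\end{itemize}
\end{theorem}

This applies to every ring-indecomposable algebra satisfying (S) which is graded by path length over an algebraically closed field.
For trivial extensions, and with boundedness in place of (a), the equivalence of (a) and (b) is proved in \cite{CDIM}.
Our construction of the cluster tilting module follows the method of Darp\"o and Iyama \cite{DI}.

\section{Preliminaries}

From now on $\Lambda$ satisfies (S).
Since $\Lambda$ is self-injective, $\Omega$ is an autoequivalence of $\ul{\mod}\Lambda$.
If $X$ is indecomposable and non-projective, then so is $\Omega^iX$ for every $i\in\Z$.
The $i$-th term of a minimal projective resolution of $X$ has at most $\beta_i(X)$ indecomposable summands, so
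\begin{equation}\label{size}
\dim_k\Omega^iX\le\beta_i(X)\dim_k\Lambda.
\end{equation}

Fix a minimal projective resolution $P_\bullet\to\Lambda$ over $\Lambda^e$, and put
\[B_i:=\Omega^i_{\Lambda^e}(\Lambda)\qquad(i\ge0).\]
The following facts are standard (see \cite{H}).

\begin{lemma}\label{bimodule}
\begin{itemize}
\item[(a)] $B_i$ is projective as a left $\Lambda$-module and as a right $\Lambda$-module.
\item[(b)] For $X\in\mod\Lambda$, the module $X\otimes_\Lambda B_i$ is a direct sum of $\Omega^iX$ and a projective module.
\item[(c)] $B_i/JB_i\simeq\Omega^i(\Lambda/J)$ as right modules, and $B_i/B_iJ\simeq\Omega^i(\Lambda/J)$ as left modules.
\item[(d)] $\dim_kB_i\le\beta_i(\Lambda/J)(\dim_k\Lambda)^2$.
\end{itemize}
\end{lemma}

\begin{proof}
(a) By induction on $i$, the sequences $0\to B_{i+1}\to P_i\to B_i\to0$ split as sequences of left modules and as sequences of right modules.

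(b) These sequences remain exact after applying $X\otimes_\Lambda-$, and each $X\otimes_\Lambda P_i$ is projective.
So $X\otimes_\Lambda P_\bullet$ is a projective resolution of $X$ whose $i$-th kernel is $X\otimes_\Lambda B_i$.

(c) Since $\Lambda/J$ is separable, the radical of the $\Lambda^e$-module $P_i$ is $JP_i+P_iJ$, and it contains $B_{i+1}$.
Hence the resolution $(\Lambda/J)\otimes_\Lambda P_\bullet$ is minimal. The second statement is symmetric.

(d) By (c), the left module $B_i$ is generated by $\dim_k\Omega^i(\Lambda/J)$ elements. Now use \eqref{size}.
\end{proof}

Let $k$ be algebraically closed, $V$ a finite dimensional vector space and $Z$ an affine variety, not necessarily irreducible.
A \emph{family of $\Lambda$-modules} on $V$ assigns to each $x\in Z$ a $\Lambda$-module structure $V_x$ on $V$, in such a way that the action $\rho_x(\lambda)\in\End_k(V)$ of each $\lambda\in\Lambda$ is a regular function of $x$.
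The next lemma is the deformation argument mentioned in the introduction.

\begin{lemma}\label{open}
Let $(V_x)_{x\in Z}$ be a family of $\Lambda$-modules.
Assume that $V_z\simeq S\oplus Q$ for some $z\in Z$, where $S$ is simple and $Q$ is projective.
Then $V_x\simeq S\oplus Q$ for all $x$ in an open neighbourhood of $z$.
\end{lemma}

\begin{proof}
Write $Q=\bigoplus_ae_a\Lambda$ with idempotents $e_a$.
Choose a monomorphism $f:Q\to V_z$, and put $v_a:=f(e_a)\in V$.
For $x\in Z$, define a morphism of $\Lambda$-modules
\[f_x:Q\to V_x,\qquad f_x(\lambda):=\rho_x(\lambda)(v_a)\quad(\lambda\in e_a\Lambda).\]
It depends regularly on $x$, and $f_z=f$. So $f_x$ is injective for $x$ near $z$.
Since $Q$ is also an injective module, we obtain $V_x\simeq S_x\oplus Q$ for some module $S_x$.

For an idempotent $e\in\Lambda$, the ranks of $\rho_x(e)$ and $\rho_x(1-e)$ are lower semicontinuous in $x$, and their sum is $\dim_kV$.
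Hence both are locally constant.
Let $e$ run through a complete set of orthogonal primitive idempotents.
After shrinking the neighbourhood, we have $\dim_kS_xe=\dim_kSe$ for all these $e$.
These numbers are the multiplicities of the composition factors, so $S_x\simeq S$.
\end{proof}

We shall also use the following form of the noetherian property.

\begin{lemma}\label{accumulation}
Let $Z$ be a noetherian topological space, and $(x_i)_{i\in I}$ a family of points of $Z$ indexed by an infinite set.
Then there exists $i\in I$ such that every open neighbourhood of $x_i$ contains $x_j$ for infinitely many $j\in I$.
\end{lemma}

\begin{proof}
Otherwise each $x_i$ has an open neighbourhood $U_i$ which contains $x_j$ for only finitely many $j$.
As $Z$ is noetherian, $\bigcup_iU_i$ is the union of finitely many of the $U_i$. Then $I$ is finite, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main}}

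\subsection{Periodicity of simple modules}

The key step is the following.

\begin{proposition}\label{key}
Assume that $k$ is algebraically closed and that $\beta_i(\Lambda/J)$ does not tend to infinity.
Then there exists $N>0$ such that $\Omega^NS\simeq S$ for every simple $\Lambda$-module $S$.
\end{proposition}

\begin{proof}
(i) We place infinitely many of the bimodules $B_i$ in one variety.

By Lemma \ref{bimodule}(d), the dimension of $B_i$ is bounded on an infinite set of indices.
There are only finitely many projective left modules of bounded dimension.
So by Lemma \ref{bimodule}(a) there are a projective left $\Lambda$-module $L$ and an infinite set $I$ of indices such that $B_i\simeq L$ as left modules for all $i\in I$.

Put $E:=\End_\Lambda(L)^{\op}$, so that $L$ is a $(\Lambda,E)$-bimodule.
Let $Z$ be the set of $k$-algebra homomorphisms $\Lambda\to E$.
It is a closed subset of the affine space $\Hom_k(\Lambda,E)$.
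Each $x\in Z$ makes $L$ into a $\Lambda$-bimodule $L_x$.
For every $i\in I$ we choose $x_i\in Z$ with $L_{x_i}\simeq B_i$.

(ii) We choose a base point and a neighbourhood of it.

Fix $i\in I$ as in Lemma \ref{accumulation}.
Let $S$ be a simple module, and put $Y:=\Omega^{-i}S$.
The vector space $V:=Y\otimes_\Lambda L$ is a right $E$-module.
Restriction along $x\in Z$ gives a family of $\Lambda$-modules
\[V_x=Y\otimes_\Lambda L_x.\]
By Lemma \ref{bimodule}(b), we have $V_{x_i}\simeq S\oplus Q$ with $Q$ projective.
By Lemma \ref{open}, there is an open neighbourhood $U_S$ of $x_i$ such that $V_x\simeq S\oplus Q$ for all $x\in U_S$.
Let $U$ be the intersection of the sets $U_S$ over the finitely many isomorphism classes of simple modules.

(iii) We obtain the period.

By the choice of $i$, there exists $j\in I$ with $j>i$ and $x_j\in U$.
For every simple module $S$, we then have isomorphisms
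\[\Omega^{j-i}S\simeq\Omega^j(\Omega^{-i}S)\simeq(\Omega^{-i}S)\otimes_\Lambda B_j\simeq S\]
in $\ul{\mod}\Lambda$.
The first and last modules are indecomposable and non-projective, so they are isomorphic in $\mod\Lambda$.
Thus $N:=j-i$ has the required property.
\end{proof}

\subsection{Passage to bimodules}

We now prove Theorem \ref{main}. The implication (b)$\Rightarrow$(a) is trivial.

(a)$\Rightarrow$(c)
Let $K$ be an algebraic closure of $k$, and put $\Lambda_K:=\Lambda\otimes_kK$.
Since $\Lambda/J$ is separable, $J\otimes_kK$ is the radical of $\Lambda_K$.
So extension of scalars preserves minimal projective resolutions and Betti numbers.
Also $\Lambda_K$ satisfies (S).
Indeed, a self-injective algebra has no simple projective module if and only if its socle lies in its radical, and the socle is the annihilator of the radical.

Proposition \ref{key} gives $N>0$ with
\[\Omega^N(\Lambda/J)\otimes_kK\simeq(\Lambda/J)\otimes_kK.\]
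By the Noether-Deuring theorem, $\Omega^N(\Lambda/J)\simeq\Lambda/J$.
Hence $\Omega^N$ permutes the simple $\Lambda$-modules, and a power of it fixes each of them.

(c)$\Rightarrow$(d)
We have $\Omega^N(\Lambda/J)\simeq\Lambda/J$ as right modules.
Applying $D$, we have the same isomorphism for left modules.
Put $B:=B_N$.
By Lemma \ref{bimodule}(c), the right module $B/JB$ is semisimple, so $BJ\subset JB$.
By symmetry $JB\subset BJ$.
Thus $B/BJ=B/JB$ is isomorphic to $\Lambda/J$ both as a right module and as a left module.
By Lemma \ref{bimodule}(a), it follows that $B$ is isomorphic to $\Lambda$ on each side.

The left action is therefore given by an algebra homomorphism
\[\sigma:\Lambda\to\End_\Lambda(B_\Lambda)\simeq\Lambda.\]
It is injective because $B$ is a faithful left module.
So $\sigma$ is an automorphism, and $B\simeq{}_\sigma\Lambda$.

(d)$\Rightarrow$(b)
If $B_N\simeq{}_\sigma\Lambda$, then $\Omega^N(\Lambda/J)\simeq\Lambda/J$ by Lemma \ref{bimodule}(c).
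So the Betti numbers of $\Lambda/J$ are periodic.
\qed

\subsection{Finite tensor categories}

We prove Corollary \ref{tensor}.
In a finite tensor category the tensor product is exact in each variable, the tensor product of any object with a projective object is projective, and projective objects are injective \cite[\S2]{EO}.
Hence $\CC$ is the module category of the product of a semisimple algebra and an algebra $\Lambda$ satisfying (S).
Since $\CC$ is not semisimple, the simple object $\mathbf 1$ is not projective, so it is a $\Lambda$-module.

Let $c$ be the maximal length of a tensor product of two simple objects.
For a simple object $S$, the complex $S\otimes P_\bullet$ is a projective resolution of $S$, and the length of $S\otimes P_i$ is at most $c$ times that of $P_i$.
Thus $\beta_i(\Lambda/J)$ does not tend to infinity.
By Theorem \ref{main}, there is an isomorphism $\Omega^N\mathbf 1\simeq\mathbf 1$ with $N>0$.

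This isomorphism represents a class $u\in\Ext^N_\CC(\mathbf 1,\mathbf 1)$.
For every $X\in\CC$ and $i>0$, multiplication by $u$ is a bijection
\[\Ext^i_\CC(\mathbf 1,X)\to\Ext^{i+N}_\CC(\mathbf 1,X).\]
So $\Ext^*_\CC(\mathbf 1,X)$ is generated over $k[u]$ by its finite dimensional part of degree at most $N$.
\qed

\section{Cluster tilting modules and rigid modules}

We use three facts about an $n$-cluster tilting module $M$ over a self-injective algebra. The first two are proved in \cite{I1}, and the third is a case of \cite[Th.~2.2(b)]{I3}.
\begin{itemize}
\item[(F1)] The functor $\tau_n=\tau\Omega^{n-1}$ permutes the indecomposable non-projective direct summands of $M$.
\item[(F2)] Every module $X$ has a resolution $0\to M_{n-1}\to\cdots\to M_0\to X\to0$ with $M_j\in\add M$.
\item[(F3)] A module $M'$ which has all indecomposable projective modules as summands is $n$-cluster tilting if $\Ext^i(M',M')=0$ for $0<i<n$ and $\gl\End(M')\le n+1$.
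\end{itemize}

The next lemma is the theorem of Erdmann and Holm \cite{EH}. We recall its short proof.

\begin{lemma}\label{EH}
If $\Lambda$ has an $n$-cluster tilting module $M$, then every $\Lambda$-module has bounded Betti numbers.
\end{lemma}

\begin{proof}
On $\ul{\mod}\Lambda$ we have $\tau\simeq\nu\Omega^2$, so $\tau_n\simeq\nu\Omega^{n+1}$.
By (F1) there is $\ell>0$ with $\nu^\ell\Omega^{(n+1)\ell}M\simeq M$ in $\ul{\mod}\Lambda$.
Since $\nu$ is an autoequivalence of $\mod\Lambda$, it preserves lengths and commutes with $\Omega$.
Thus the modules $\Omega^iM$ have bounded length, and $M$ has bounded Betti numbers.
For an arbitrary module $X$, the resolution in (F2) gives
\[\beta_i(X)\le\sum_{j=0}^{n-1}\beta_{i-j}(M_j)\qquad(i\ge n-1).\qedhere\]
\end{proof}

Theorem \ref{CT} follows from Lemma \ref{EH} and Theorem \ref{main}.
\qed

\medskip
We next prove Corollary \ref{rigid}.
Under either hypothesis $\beta_i(\Lambda/J)$ does not tend to infinity, by Lemma \ref{EH}.

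(a) First let $k$ be algebraically closed.
By Theorem \ref{main}, we have $B_{N_0}\simeq{}_\sigma\Lambda$ for some $N_0>0$ and $\sigma$.
Choose $r>0$ such that $\sigma^r$ lies in the identity component $G$ of the algebraic group $\Aut(\Lambda)$, and put $N:=rN_0$.
By Lemma \ref{bimodule}(b), $\Omega^NX$ is isomorphic in $\ul{\mod}\Lambda$ to the twist of $X$ by an element of $G$.

Assume $\Ext^1_\Lambda(X,X)=0$, and put $d:=\dim_kX$.
By Voigt's lemma, the $\GL_d$-orbit $\mathcal O$ of $X$ is open in the variety of $d$-dimensional $\Lambda$-modules.
So its closure is an irreducible component.
The group $G$ acts on this variety by twisting, and the action commutes with that of $\GL_d$.
As $G$ is connected, it preserves each irreducible component.
For $g\in G$, the sets $g\mathcal O$ and $\mathcal O$ are therefore open orbits in the same component, and they coincide.
Thus $\Omega^NX\simeq X$ in $\ul{\mod}\Lambda$.

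For general $k$, take the integer $N$ just obtained for $\Lambda_K$.
If $\Ext^1_\Lambda(X,X)=0$, then the same holds for $X\otimes_kK$.
So $\Omega^{N+1}X$ and $\Omega X$ become isomorphic over $K$.
By the Noether-Deuring theorem they are isomorphic, and the assertion follows.

(b) By (a), we have $\ul{\End}_\Lambda(X)\simeq\Ext^N_\Lambda(X,X)=0$.

(c) Every module is orthogonal to the projective modules, and $\Lambda$ is not semisimple.
So an $m$-cluster tilting subcategory contains a non-projective module $X$.
Since $\Ext^i_\Lambda(X,X)=0$ for $0<i<m$, we have $m\le N$ by (b).
\qed

\medskip
Finally we prove Corollary \ref{correspondence}.
Over a perfect field, a basic algebra satisfying (S) occurs in (a) for a given $n$ if and only if $\Omega^{n+2}_{\Lambda^e}(\Lambda)$ is isomorphic to an invertible bimodule \cite{JM}.
Invertible bimodules over a basic algebra have the form ${}_\sigma\Lambda$.
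So (a) implies that $\Lambda$ is twisted periodic.
Conversely, if $B_N$ is invertible, then so is $B_{3N}$, and (a) holds with $n=3N-2$.
The assertion now follows from Theorem \ref{main}.
\qed

\section{$n$-cluster tilting for coverings}

In this section $\Lambda$ is as in Theorem \ref{covering}.
We write $\mod^\Z\Lambda$ for the category of graded modules and $X(i)$ for the shift with $X(i)_j=X_{i+j}$.
For $X\in\mod^\Z\Lambda$, put $X_{\le0}:=X/X_{>0}$.
Choose $\ell$ with $\Lambda_i=0$ for $i>\ell$, and put
\[T:=\bigoplus_{i=0}^{\ell}\Lambda(i)_{\le0}.\]

We need two results from the literature.
\begin{itemize}
\item[(Y)] (Yamaura \cite{Y}) The algebra $A:=\End_{\ul{\mod}^\Z\Lambda}(T)$ has finite global dimension, and there is a triangle equivalence $\ul{\mod}^\Z\Lambda\simeq\DD:=\DD^{\rm b}(\mod A)$ which sends $T$ to $A$.
\item[(I)] (Iyama \cite[Th.~1.23]{I3}) Let $\SSS$ be the Serre functor of $\DD$, and put $\SSS_n:=\SSS\circ[-n]$. If $\gl A<n$, then $\add\{\SSS_n^iA\mid i\in\Z\}$ is an $n$-cluster tilting subcategory of $\DD$.
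\end{itemize}
By Auslander-Reiten duality, the Serre functor of $\ul{\mod}^\Z\Lambda$ is $\nu\Omega$.
So under the equivalence in (Y) we have
\begin{equation}\label{Serre}
\SSS_n\simeq\nu\Omega^{n+1}.
\end{equation}

\subsection{The orbit of the tilting object}

\begin{lemma}\label{shift}
Let $F$ be an autoequivalence of $\mod^\Z\Lambda$ which commutes with the shift.
Then $F^rT\simeq T(a)$ for some $r>0$ and $a\in\Z$.
\end{lemma}

\begin{proof}
The graded simple modules are the shifts of the finitely many simple modules $S$ concentrated in degree zero.
Choose $r>0$ such that $F^rS\simeq S(a_S)$ for each $S$, with integers $a_S$.
For two such modules $S,S'$ and $w\in\Z$, we have
\[\Ext^1_{\mod^\Z\Lambda}(S,S'(w))\simeq\Ext^1_{\mod^\Z\Lambda}(S,S'(w+a_{S'}-a_S)).\]
These groups vanish for almost all $w$.
Hence $a_S=a_{S'}$ whenever $\Ext^1_\Lambda(S,S')\ne0$.
Since $\Lambda$ is ring-indecomposable, all $a_S$ are equal to one integer $a$.

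The autoequivalence $G:=F^r\circ(-a)$ fixes every graded simple module up to isomorphism.
So it fixes the projective modules $\Lambda(i)$.
The module $X_{>0}$ is the largest submodule of $X$ all of whose composition factors lie in positive degrees.
Thus $G(X_{\le0})\simeq(GX)_{\le0}$, and we obtain $GT\simeq T$.
\end{proof}

\begin{proposition}\label{orbit}
Assume that $B_N\simeq{}_\sigma\Lambda$ for some $N>0$ and $\sigma$.
Let $n>\gl A$ be an integer such that $N$ divides $n+1$.
Then there exist $r>0$ and $c\in\Z\setminus\{0\}$ such that $\SSS_n^rT\simeq T(c)$ in $\ul{\mod}^\Z\Lambda$.
\end{proposition}

\begin{proof}
The minimal resolution $P_\bullet$ can be chosen graded, so $B_N$ is a graded bimodule.
It is invertible, and its inverse $\Hom_\Lambda(B_N,\Lambda)$ is graded as well.
Hence $-\otimes_\Lambda B_N$ is an autoequivalence of $\mod^\Z\Lambda$ which commutes with the shift.
It induces $\Omega^N$ on the stable category.
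The functor $\nu$ is also an autoequivalence commuting with the shift.

Apply Lemma \ref{shift} to both functors, with a common exponent $r$.
We obtain integers $a,b$ with $\Omega^{rN}T\simeq T(a)$ and $\nu^rT\simeq T(b)$ in $\ul{\mod}^\Z\Lambda$.
By \eqref{Serre},
\[\SSS_n^rT\simeq T(c),\qquad c:=b+a(n+1)/N.\]
Since $\gl A<n$, the functor $\SSS_n$ sends $\DD^{\ge0}$ into $\DD^{\ge1}$, where we use the standard $t$-structure.
So $\SSS_n^rA\not\simeq A$, and therefore $c\ne0$.
\end{proof}

\subsection{Proof of Theorem \ref{covering}}

The implication (c)$\Rightarrow$(b) is trivial.

(b)$\Rightarrow$(a)
By Lemma \ref{EH}, every $\Lambda^{[m]}$-module has a projective resolution whose terms have bounded dimension.
Apply this to $\Lambda/J$ placed in degree zero, and forget the grading.
The result is a projective resolution of the $\Lambda$-module $\Lambda/J$ with the same property.

(a)$\Rightarrow$(c)
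By Theorem \ref{main}, Proposition \ref{orbit} applies to infinitely many $n$.
Fix one of them, take $r$ and $c$ as there, and put $m:=|c|$.
Represent each $\SSS_n^iT$ by a graded module, and define
\[M:=\bigoplus_{j=0}^{m-1}\Lambda(j)\ \oplus\ \bigoplus_{i=0}^{r-1}\SSS_n^iT,
\qquad\UU:=\add\{M(mj)\mid j\in\Z\}\subset\mod^\Z\Lambda.\]
The category $\UU$ contains all graded projective modules.
By Proposition \ref{orbit}, its image in $\ul{\mod}^\Z\Lambda$ is $\add\{\SSS_n^iT\mid i\in\Z\}$, which is $n$-cluster tilting by (Y) and (I).
We regard $M$ as a $\Z/m\Z$-graded module and check the conditions of (F3) for $\Lambda^{[m]}$.

(i) All indecomposable projective $\Lambda^{[m]}$-modules are summands of $M$, and for $0<i<n$ we have
\[\Ext^i_{\Lambda^{[m]}}(M,M)=\bigoplus_{j\in\Z}\Ext^i_{\mod^\Z\Lambda}(M,M(mj))=0.\]

(ii) We show that every $X\in\mod^\Z\Lambda$ has a resolution
\begin{equation}\label{resolution}
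0\to U_{n-1}\to\cdots\to U_0\to X\to0
\end{equation}
with $U_i\in\UU$ which remains exact under $\Hom_{\mod^\Z\Lambda}(U,-)$ for all $U\in\UU$.

Only finitely many of the modules $M(mj)$ have non-zero morphisms to $X$.
So $X$ has a right $\UU$-approximation, and it is surjective because $\UU$ contains the projective modules.
Put $X_0:=X$, and let $X_{i+1}$ be the kernel of a right $\UU$-approximation $U_i\to X_i$.
Induction on $i$ with the long exact sequences gives
\[\Ext^j_{\mod^\Z\Lambda}(\UU,X_i)=0\qquad(0<j\le i<n).\]
Hence $U_{n-1}:=X_{n-1}$ belongs to $\UU$.

(iii) We show that $\Gamma:=\End_{\Lambda^{[m]}}(M)$ has global dimension at most $n+1$.

The algebra $\Gamma=\bigoplus_{j\in\Z}\Hom_{\mod^\Z\Lambda}(M,M(mj))$ is $\Z$-graded.
The left exact functor
\[H:=\bigoplus_{j\in\Z}\Hom_{\mod^\Z\Lambda}(M,-(mj)):\mod^\Z\Lambda\to\mod^\Z\Gamma\]
identifies $\UU$ with the category of graded projective $\Gamma$-modules.
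So any graded $\Gamma$-module is the cokernel of $Hf$ for a morphism $f$ in $\UU$.
The kernel of $Hf$ is $HX$, where $X$ is the kernel of $f$, and it has projective dimension at most $n-1$ by \eqref{resolution}.
Thus graded $\Gamma$-modules have projective dimension at most $n+1$.
The radical of a finite dimensional $\Z$-graded algebra is a graded ideal, so this bound applies to the quotient of $\Gamma$ by its radical.
Hence $\gl\Gamma\le n+1$.

By (i), (iii) and (F3), $M$ is an $n$-cluster tilting $\Lambda^{[m]}$-module.
\qed

\end{document}
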